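\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}
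\newcommand{\MB}{M_{\mathrm B}}\newcommand{\WG}{\mathsf W}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cO}{\mathcal O}
\newcommand{\fr}{\mathfrak r}\newcommand{\ft}{\mathfrak t}
\newcommand{\pH}{{}^{p}\!\mathcal H}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\WH}{WH}\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{An arithmetic $P=W$ theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a punctured curve over a finite field of characteristic $p$, and
fix generic tame semisimple local monodromy of rank $n$. Frobenius fixes
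finitely many $\ell$-adic local systems with this monodromy. Their number is
governed by the cohomology of a moduli space of parabolic Higgs bundles, but
this number does not see the filtration in the $P=W$ theorem.

For every genus and every $n<p$, we show that the missing grading appears when
each local system is weighted by its adjoint $L$-function. The sum of the
quotients $L(s)/L(0)$ equals the trace of Frobenius on the cohomology of the
Higgs moduli space, graded by perversity. The identity has the exact form of a
holomorphic Lefschetz formula. Together with $P=W$, it recovers every mixed
Hodge number of the complex character variety from first moments of
$L$-functions. In genus zero the first moment is the mixed Hodge polynomial
itself.

The proof evaluates in two ways a series counting sections of absolutely
indecomposable parabolic bundles. Spectral curves give the perverse filtration,
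and Rankin--Selberg integrals give the $L$-functions. A vanishing theorem
obtained from the first evaluation determines the ramified factors in the
second.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}\label{sec:intro}

\subsection{Two moduli problems on a curve over a finite field}

Let $k=\F_q$ have characteristic $p$. Let $C$ be a smooth projective
geometrically connected curve of genus $g$ over $k$, and let $D\subset C(k)$ be
a nonempty finite set. Fix a rank $n$ with $2\le n<p$. For each $x\in D$ fix a
composition $\mu_x=(\mu_{x,i})_i$ of $n$, and put
\begin{equation}\label{eq:N}
 2N=(2g-2)n^2+2+\sum_{x\in D}\Bigl(n^2-\sum_i\mu_{x,i}^2\Bigr).
\end{equation}
We identify $\Ql$ with $\C$ for a prime $\ell\ne p$, and write $F$ for the
geometric Frobenius.

\emph{The Galois side.} The inertia group at $x$ has $k^\times$ as a tame
quotient. Choose characters $\theta_{x,i}$ of $k^\times$, pairwise distinct for
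each $x$. Let $\cL$ be the set of isomorphism classes of rank $n$ local systems
$\rho$ on $(C\setminus D)_{\bar k}$ such that $F^*\rho\cong\rho$ and inertia at
each $x$ acts by $\bigoplus_i\theta_{x,i}^{\oplus\mu_{x,i}}$.

For generic characters (Definition~\ref{def:generic}) every such $\rho$ is
irreducible, so Frobenius acts canonically on $\End\rho$. With $\jmath$ the
inclusion of $C\setminus D$ in $C$, put
\[
 T_\rho=H^1(C_{\bar k},\jmath_*\End\rho),\qquad
 P_\rho(z)=\det(1-zF\mid T_\rho).
\]
The space $T_\rho$ is the tangent space to the deformations of $\rho$ with
fixed local monodromy. It has dimension $2N$ and is pure of weight one, so
$P_\rho(1)\ne0$. For $z=q^{-s}$, the polynomial $P_\rho$ is the adjoint
$L$-function of $\rho$ times the numerator of the zeta function of $C$.

\emph{The Dolbeault side.} A \emph{parabolic bundle} $E_\bullet$ is a vector
bundle $E$ of rank $n$ with, for each $x\in D$, a flag in $E_x$ whose graded
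pieces $\gr_{x,i}$ have dimensions $\mu_{x,i}$. Choose a degree $d$ and
parabolic weights such that no numerical type of proper subbundle has the slope
of $E_\bullet$; for example, take $d=1$ and small weights. Let $M$ be the moduli
space of stable pairs $(E_\bullet,\varphi)$ of degree $d$, where
$\varphi:E\to E\otimes\omega_C(D)$ has residues strictly lowering the flags. It
is smooth of dimension $2N$, and its Hitchin map $h:M\to\mathcal A$ is
projective. The \emph{perverse filtration} is
\[
 P_mH^j(M)=\operatorname{im}\bigl[H^{j-N}(\mathcal A,{}^p\tau_{\le m}
 Rh_*\Ql[N])\to H^j(M)\bigr].
\]

\subsection{What the weight filtration counts}

Over $\C$, nonabelian Hodge theory identifies the analogue of $M$ topologically
with a character variety $\MB$. The $P=W$ identity says that $P_m$ becomes
$W_{2m}=W_{2m+1}$. The common invariant of the two filtrations is the mixed
Hodge polynomial
\[
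 \WH(\MB;u,t)=\sum_{m,j}\dim\Gr^W_{2m}H^j(\MB)\,u^mt^j .
\]
The earlier work falls into three groups.
\begin{itemize}[leftmargin=2em]
\item The identity was conjectured by de~Cataldo--Hausel--Migliorini
\cite{dCHM12}. For $\GL_n$ it was proved by Maulik--Shen \cite{MS24} and by
Hausel--Mellit--Minets--Schiffmann \cite{HMMS}; see also \cite{MSY25}. Su
\cite{Su26} treats all reductive groups with generic boundary conditions, and
Huang--Su \cite{HS26} treat the geometric form of the conjecture.
\item Two specializations of $\WH$ come from counting. The value at $t=-1$ is
obtained by counting points of $\MB$ \cite{HRV08,HLRV11}. The value at $u=1$ is
obtained by counting Higgs bundles \cite{Sch16,Mel20}.
\item Drinfeld \cite{Dri81} found that the number of Frobenius-fixed local
systems of rank two resembles a Lefschetz number, and Deligne \cite{Del15}
conjectured this in general. In the generic case the count is related to
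indecomposable parabolic bundles by an argument of Arinkin
\cite[Theorem~3.5]{Del15}; see also \cite{DGT16}. Yu expressed it through Higgs
bundles \cite{Yu23a,Yu23b}. A recent $p$-adic approach to the count is
\cite{Iso26}.
\end{itemize}
The counts in the last group again see only the specialization $u=1$. They
leave open whether the filtration has any meaning for $\ell$-adic local systems.

Deligne's point of view suggests an answer. Imagine that $\cL$ is the fixed set
of an endomorphism $F$ of the character variety. The holomorphic Lefschetz
formula \cite{AB68} would then compute the trace of $F$ on the $m$th graded
piece of the Hodge filtration as the coefficient of $z^m$ in
$\sum_\rho\det(1-zF\mid T_\rho)/\det(1-F\mid T_\rho)$. Since $H^*(\MB)$ is of
Hodge--Tate type, that piece is $\Gr^W_{2m}$. This is only a heuristic:
Frobenius does not act on $\MB$, and $\MB$ is not compact. We prove that the
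predicted formula nevertheless holds exactly, with $P$ in the place of $W$.

\subsection{Main results}

We use the genericity condition of \cite[Definition~2.1.1]{HLRV11}.

\begin{definition}\label{def:generic}
The characters $\theta$ are \emph{generic} if
$\prod_{x,i}\theta_{x,i}^{\mu_{x,i}}=1$ and
$\prod_{x,i}\theta_{x,i}^{e_{x,i}}\ne1$ whenever
\begin{equation}\label{eq:subtype}
 0\le e_{x,i}\le\mu_{x,i},\qquad \sum_ie_{x,i}=r\quad(x\in D),\qquad 0<r<n.
\end{equation}
\end{definition}

\begin{example}[Closed curves]
Take $D=\{x\}$, $\mu_x=(n)$, and a character of order $n$. Then $\End\rho$ is
unramified, and $M$ is the moduli space of stable Higgs bundles on $C$ of degree
prime to $n$. This is the setting of the original $P=W$ conjecture.
\end{example}

\begin{mainthm}[Arithmetic $P=W$]\label{thm:main}
Let $p>n$ and let $\theta$ be generic. Then
\begin{equation}\label{eq:main}
 \sum_{\rho\in\cL}\frac{\det(1-zF\mid T_\rho)}{\det(1-F\mid T_\rho)}
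 =\sum_{m,j}(-1)^j(qz)^m\Tr\bigl(F^{-1}\mid\Gr^P_mH^j(M)\bigr).
\end{equation}
\end{mainthm}

At $z=1$ the left side is $|\cL|$, and \eqref{eq:main} is the known count. To our
knowledge the identity as polynomials in $z$ is new. Let $\mathsf M_r(z)$ be the
left side of \eqref{eq:main} with $F$ replaced by $F^r$, also in the definition
of $\cL$. We call it the \emph{first moment} over $\F_{q^r}$.

\begin{maincor}[The moments determine the graded dimensions]\label{cor:table}
There are unique finite multisets $B_{m,j}$ of Weil numbers of absolute value
$q^{m-j/2}$ such that
\[
 \mathsf M_r(z)=\sum_{m,j}(-1)^jz^m\sum_{\beta\in B_{m,j}}\beta^r\qquad(r\ge1).
\]
They satisfy $|B_{m,j}|=\dim\Gr^P_mH^j(M)$.
\end{maincor}

\begin{maincor}[The weight filtration]\label{cor:betti}
Let $(C,D)$ be defined over a number field. Let $\MB$ be a nonempty generic
semisimple $\GL_n$-character variety of $C(\C)\setminus D$, whose eigenvalues are
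roots of unity with multiplicities $\mu$. For the reduction of $(C,D)$ at all but
finitely many primes, and for every generic $\theta$ of type $\mu$:
\begin{enumerate}[label=(\roman*)]
\item $|B_{m,j}|=\dim\Gr^W_{2m}H^j(\MB)$ for all $m,j$;
\item $\sum_{\rho\in\cL}1/P_\rho(1)=1$;
\item if $g=0$, then
$\sum_{\rho\in\cL}P_\rho(z)/P_\rho(1)=\WH(\MB;qz,q^{-1/2})$.
\end{enumerate}
\end{maincor}

\begin{remark}
(1) The genus, the rank and the multiplicities are arbitrary. In particular the
$\mu_{x,i}$ may have a common divisor.

(2) The proof of Theorem~\ref{thm:main} uses neither nonabelian Hodge theory nor
complex $P=W$. The latter enters only in Corollary~\ref{cor:betti}, and we do not
give a new proof of it.

(3) We treat only $\GL_n$. We expect an analogue for every reductive group, but
do not prove one: Rankin--Selberg integrals and Hilbert schemes of spectral
curves are both special to $\GL_n$. Nongeneric and wild monodromy are not
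treated.

(4) We do not prove the closed formulas for $\WH$ conjectured in
\cite{HRV08,HLRV11}. By Corollary~\ref{cor:betti} they become statements about
first moments of $L$-functions.
\end{remark}

\subsection{Strategy of the proof}

Both sides of \eqref{eq:main} are compared with the \emph{section series}
\begin{equation}\label{eq:S}
 S(z)=\sum_{E_\bullet}|\PP H^0(E)|\,z^{\chi(E)},\qquad
 |\PP H^0(E)|=\frac{q^{h^0(E)}-1}{q-1}.
\end{equation}
The sum runs over the isomorphism classes of absolutely indecomposable parabolic
bundles over $k$, of all degrees.

\emph{Generic residues} (\S\ref{sec:residues}). We allow the Higgs field an
auxiliary pole and give it generic residues. A signed average over the rational
forms of these residues detects exactly the absolutely indecomposable bundles.
This combines the method of Crawley-Boevey and Van den Bergh \cite{CV04} with the
M\"obius inversion of \cite{HLRV11}.

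\emph{The perverse filtration} (\S\ref{sec:dolbeault}). For generic residues all
spectral curves are integral, and a Higgs bundle with a section is a point of a
Hilbert scheme. The Macdonald formula of Maulik--Yun \cite{MY14} and
Migliorini--Shende \cite{MiS13} then produces the perverse grading. The use of
such pairs for Hitchin systems was proposed in \cite{CDP14}. We return to $M$ by
scaling the residues to zero and taking a Springer sign component. An auxiliary
puncture serves a similar purpose in \cite{HMMS,MSY25,Su26}.

\emph{The $L$-functions} (\S\ref{sec:automorphic}). The function $|\PP H^0(E)|$
gives a mirabolic Eisenstein series. Thus $S(z)$ is a trace weighted by an
Eisenstein series, in the manner of Jacquet and Zagier \cite{JZ87}; see
\cite{Yan20} for $\GL_n$ over number fields. Each cusp form contributes its
Rankin--Selberg $L$-function times an unknown Laurent polynomial. The Dolbeault
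evaluation bounds the degrees in which an indecomposable bundle can have
sections, and this bound forces the unknown factor to be a monomial.

\begin{example}[The four-punctured sphere]
Let $n=2$, $g=0$, $|D|=4$, with full flags. Here $N=1$ and
$\WH=1+4ut^2+u^2t^2$. Write $P_\rho=1-a_\rho z+qz^2$. The first moment is
$1+4z+qz^2$, that is,
\[
 \sum_\rho\frac1{q+1-a_\rho}=1,\qquad \sum_\rho\frac{a_\rho}{q+1-a_\rho}=-4 .
\]
At $z=1$ we recover $|\cL|=q+5$. The section series is
$S(z)=1+(q+5)z+(q+5)(q+1)z^2+\cdots$, whose constant term comes from the unique
indecomposable parabolic structure on $\cO\oplus\cO(-2)$. Multiplying by
$(1-z)(1-qz)$ gives $1+4z+qz^2$ again.
\end{example}

\subsection{Organization}

Section~\ref{sec:background} states the results that we quote. The argument then
runs as follows:
\begin{center}
\begin{tabular}{l}
Propositions~\ref{prop:count}, \ref{prop:spectral} and~\ref{prop:deform}
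$\Longrightarrow$ Theorem~\ref{thm:dolbeault} (the Dolbeault evaluation)\\
\quad$\Longrightarrow$ Corollary~\ref{cor:vanishing} (vanishing)
$\Longrightarrow$ Theorem~\ref{thm:automorphic} (the automorphic evaluation).
\end{tabular}
\end{center}
Section~\ref{sec:proof} deduces the main results from the two evaluations.

\subsection*{Conventions}
Cohomology is taken over $\bar k$ with coefficients in $\Ql$. Traces on
complexes are alternating sums. We put $\WG=S_n$, $b=n(n-1)/2$ and $N'=N+b$, and
fix a nontrivial additive character $\psi$ of $k$. Subalgebras contain the unit.
From now on $\theta$ is generic.

\section{Background}\label{sec:background}

\subsection{Perverse traces}

Let $h:X\to\mathcal A$ be projective, with $X$ smooth of pure dimension $2e$ over
$k$. Put $\cP_m=\pH^m(Rh_*\Ql[e])$ and define the \emph{perverse trace}
\[
 \mathsf T_X(z)=\sum_m(-1)^{e+m}z^m\sum_{a\in\mathcal A(k)}\Tr(F_a\mid\cP_m).
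\]
It does not change if $\mathcal A$ is embedded as a closed subvariety of a larger
base. We use the decomposition theorem over $\bar k$ and relative hard Lefschetz
\cite[\S5.4]{BBD82}.

\begin{lemma}\label{lem:duality}
The right side of \eqref{eq:main} equals $q^{-N}\mathsf T_M(z)$.
\end{lemma}

\begin{proof}
Verdier duality gives $\mathbb D\cP_m\cong\cP_{2N-m}(2N)$. Relative hard
Lefschetz gives $\cP_m\cong\cP_{2N-m}(N-m)$. Hence
$\mathbb D\cP_m\cong\cP_m(N+m)$, and the trace formula gives
\[
 \sum_a\Tr(F_a\mid\cP_m)=q^{N+m}\Tr\bigl(F^{-1}\mid R\Gamma(\mathcal A,\cP_m)\bigr).
\]
By the decomposition theorem, $\Gr^P_mH^j(M)=H^{j-N-m}(\mathcal A,\cP_m)$.
\end{proof}

\begin{lemma}[Transversal restriction]\label{lem:restrict}
Let $h:X\to\mathcal A$ be a projective map of smooth varieties over $\bar k$. Let
$\beta:\mathcal A'\to\mathcal A$ be a map from a smooth variety, and put
$c=\dim\mathcal A-\dim\mathcal A'$. Suppose that $X\times_{\mathcal A}\mathcal A'$
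is smooth of pure dimension $\dim X-c$. Then $\beta^*\cP[-c]$ is perverse for
every perverse cohomology sheaf $\cP$ of $Rh_*\Ql$. If $\beta$ is a closed
embedding, the natural map $\beta^*\cP[-2c](-c)\to\beta^!\cP$ is an isomorphism.
\end{lemma}

\begin{proof}
Factoring $\beta$ through its graph reduces us to a closed embedding. The natural
map is an isomorphism for $Rh_*\Ql$, by proper base change and purity on $X$. It
is therefore an isomorphism for each direct summand, and so for $\cP$. Locally
$\mathcal A'$ is cut out by $c$ equations. Thus $\beta^*\cP[-c]$ lies in perverse
degrees $\ge0$, and $\beta^!\cP[c]$ lies in perverse degrees $\le0$.
\end{proof}

\begin{proposition}[The Macdonald formula]\label{prop:macdonald}
Let $\Sigma\to\mathcal A$ be a flat projective family of geometrically integral
curves, with planar singularities of multiplicity less than $p$. Suppose that
$\mathcal A$ is smooth of dimension $e$, and that the relative compactified
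Jacobian $h:X\to\mathcal A$ in some degree has smooth total space. For
$a\in\mathcal A(k)$,
\[
 \sum_m(-1)^{e+m}z^m\Tr\bigl(F_a\mid\pH^m(Rh_*\Ql[e])\bigr)
 =(1-z)(1-qz)\sum_{r\ge0}|\Hilb^r(\Sigma_a)(k)|\,z^r .
\]
\end{proposition}

\begin{proof}
For a versal deformation of $\Sigma_a$ this is the theorem of Maulik and Yun
\cite[Theorems~1.1 and~2.13, \S3]{MY14}. There the total space is smooth and the
perverse cohomology sheaves have full support, so they do not depend on the
degree. On an \'etale neighborhood of $a$ with the same residue field, our family
is a pullback of a versal one. By Lemma~\ref{lem:restrict}, its perverse
cohomology sheaves are the shifted pullbacks of the versal ones.
\end{proof}

We also use the \emph{contraction principle} \cite{Spr84}. Suppose that $\Gm$
acts with positive weights on an affine space with origin $o$, and that $\cQ$ is
an equivariant complex. Then the natural maps $R\Gamma(\cQ)\to o^*\cQ$ and
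$o^!\cQ\to R\Gamma_c(\cQ)$ are isomorphisms.

\subsection{Green functions}\label{subsec:green}

Let $V$ be a $k$-vector space of dimension $n$. Let $Y\in\End V$ have distinct
eigenvalues, permuted by Frobenius according to $w\in\WG$, and put $\ft=k[Y]$.
For an \'etale subalgebra $R\subset\End V$, let $Z_R$ be its centralizer in
$\GL(V)$, and put
\[
 \Gamma_R=\{\gamma\in\GL(V):\gamma^{-1}R\gamma\subset\ft\}.
\]
For $\gamma\in\Gamma_R$ and a nilpotent $\nu$ commuting with $R$, let
$Q_\gamma(\nu)$ be the value at $1+\nu$ of the Green function of $Z_R$ for the
torus $\gamma\ft^\times\gamma^{-1}$. Put
$c_w(R,\nu)=|Z_R|^{-1}\sum_{\gamma\in\Gamma_R}Q_\gamma(\nu)$.

Let $X=s+\nu$ be a Jordan decomposition in $\End V$, and let $R=k[s]$. Springer's
formula for the Fourier transform of a regular semisimple orbit \cite{Spr76},
\cite[\S2.5]{HLRV11} reads
\begin{equation}\label{eq:fourier}
 \sum_{Y'\sim Y}\psi(\tr Y'X)=\sgn(w)\,q^b\,|Z_R|^{-1}
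 \sum_{\gamma\in\Gamma_R}Q_\gamma(\nu)\,\psi(\tr Y\gamma^{-1}s\gamma),
\end{equation}
where $Y'$ runs over the conjugates of $Y$.

If $q>n$, every $R$ is generated by a unit $s$. Then $c_w(R,\nu)$ is the value at
$s(1+\nu)$ of the Deligne--Lusztig character $R_{T_w}(1)$
\cite[Theorem~4.2]{DL76}. The average of these characters is the trivial
character \cite[\S7.14]{DL76}, so
\begin{equation}\label{eq:average}
 \frac1{n!}\sum_{w\in\WG}c_w(R,\nu)=1 .
\end{equation}

\subsection{Moduli spaces}\label{subsec:moduli}

Moduli spaces of stable parabolic Higgs bundles are quasi-projective, with proper
Hitchin map, in every characteristic \cite{Yok93}. Let $\mathcal E$ be the sheaf
of endomorphisms of $E$ preserving the flags, and let
$\mathcal E^+\subset\mathcal E$ consist of those that strictly lower them. The
trace pairing makes $\mathcal E^+\otimes\omega_C(D)$ Serre dual to $\mathcal E$,
and \eqref{eq:N} gives $\chi(\mathcal E)=1-N$.

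\begin{lemma}\label{lem:M}
The perverse trace $\mathsf T_M$ is a polynomial in $z$, and $H^j(M)$ is pure of
weight $j$.
\end{lemma}

\begin{proof}
Serre duality gives a perfect pairing on the tangent spaces of $M$, of weight one
for the scaling of $\varphi$. At a fixed point the weights therefore come in
pairs $(i,1-i)$, and exactly $N$ of them are nonpositive. Every point of
$h^{-1}(0)$ has a limit at infinity, so the Bia\l ynicki-Birula decomposition
gives $\dim h^{-1}(0)\le N$. By scaling and semicontinuity all fibers have
dimension at most $N$. Hence $\cP_m=0$ for $m<0$ \cite[\S4.2.4]{BBD82}.

By contraction, $H^j(M)=H^j(h^{-1}(0))$. The first group has weights at least $j$
and the second has weights at most $j$.
\end{proof}

Now suppose that there is a point $x_0\in C(k)\setminus D$. Let $\cN$ be the
moduli space of stable pairs $(E_\bullet,\varphi)$ of degree $d$ with
$\varphi:E\to E\otimes\omega_C(D+x_0)$, subject to the following conditions. The
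residue at $x\in D$ preserves the flag and acts on each $\gr_{x,i}$ by some scalar
$\lambda_{x,i}$. The residue $Y$ at $x_0$ is arbitrary. Put
\[
 \fr=\Bigl\{((\lambda_{x,i}),Y):\sum\mu_{x,i}\lambda_{x,i}+\tr Y=0\Bigr\},\qquad
 \Lambda=\{((\lambda_{x,i}),Y)\in\fr:Y\text{ diagonal}\}.
\]

The residue map $\cN\to[\fr/\PGL_n]$ is smooth, and $M$ is the locus where all the
$\lambda_{x,i}$ and $Y$ vanish. Indeed, after framing $E_{x_0}$, the relative
deformation complex is $[\mathcal E(-x_0)\to\mathcal E^+\otimes\omega_C(D)]$. Its
$\mathbb H^2$ is dual to $\End(E_\bullet,\varphi)=k$, so the trace maps it
isomorphically onto $H^1(\omega_C)$. The trace of an obstruction is the sum of
the prescribed residues of $\tr\varphi$, which is zero.

Let $\widetilde\fr\to\fr$ and $\widetilde\cN\to\cN$ add a full flag preserved by
$Y$. The map $\widetilde\fr\to\Lambda$ is smooth. Hence
$\widetilde\cN\to\Lambda$ is smooth, and Riemann--Roch shows that its relative
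dimension is $2N'$. Enlarge the Hitchin base to
$\mathcal A=\bigoplus_{i=1}^nH^0(\omega_C(D+x_0)^{\otimes i})$. We obtain a
projective $\Gm$-equivariant map
$\widetilde h:\widetilde\cN\to\mathcal A\times\Lambda$.

The map $\widetilde\fr\to\fr\times_{\Lambda/\WG}\Lambda$ is small and birational.
The direct image of the constant sheaf is thus a shifted intersection complex,
and is equivariant for the action of $\WG$ on $\Lambda$. Over $0\in\Lambda$ this
gives the Springer action, whose sign component is $\Ql[-2b](-b)$ supported at
$Y=0$ \cite[\S2]{BM83}, \cite{AHJR14}. Pull back to
$\cN\times_{\Lambda/\WG}\Lambda$ and push forward. By proper base change,
$\cK=R\widetilde h_*\Ql$ is $\WG$-equivariant, and
\begin{equation}\label{eq:sign}
 \bigl(\cK|_{\mathcal A\times0}\bigr)^{\sgn}=Rh_*\Ql[-2b](-b),
\end{equation}
where $h$ is the Hitchin map of $M$.

\subsection{Cusp forms}\label{subsec:cusp}

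Write $K=k(C)$ and $G=\GL_n$, and let $\A$ be the ad\`ele ring of $K$. Let
$U=\prod_vU_v$, where $U_v=G(\cO_v)$ for $v\notin D$, and $U_x\subset G(\cO_x)$
stabilizes the standard flag of type $\mu_x$. The groupoid
$G(K)\backslash G(\A)/U$ is that of parabolic bundles. The sections of the bundle
attached to $\mathbf g$ are the row vectors $y\in K^n$ with $y\mathbf g$ integral.
The formula
\begin{equation}\label{eq:theta}
 \theta(\gamma)=\prod_{x,i}\theta_{x,i}\bigl(\det(\gamma\mid\gr_{x,i})\bigr)
\end{equation}
defines a character of $U$ and of each $\Aut E_\bullet$. We use three results.

\begin{enumerate}[label=(A\arabic*),leftmargin=3em]
\item\label{A:local} Let $\pi_x$ be an irreducible generic representation of
$G(K_x)$. It has a nonzero vector on which $U_x$ acts by $\theta$ exactly when its
parameter has zero monodromy operator and inertial type
$\bigoplus_i\theta_{x,i}^{\oplus\mu_{x,i}}$. This vector is then unique up to
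scalars.

Indeed, by \cite[Proposition~6.7]{MP96} these vectors can be computed in the
Jacquet module for $\prod_i\GL_{\mu_{x,i}}$. Extend each $\theta_{x,i}$ to a tame
character of $K_x^\times$. As the $\theta_{x,i}$ are distinct, a representation
with this inertial support is irreducibly induced from a unique
$\bigotimes_i(\pi_i\otimes\theta_{x,i}\circ\det)$, and this product is the whole
$\theta$-part of its Jacquet module \cite{Zel80}. Such vectors exist precisely
when every $\pi_i$ is unramified.

\item\label{A:global} Cuspidal representations $\pi$ of $G(\A)$ with central
character of finite order correspond bijectively to irreducible rank $n$
$\ell$-adic representations of the Galois group of $K$ with determinant of finite
order. The bijection is compatible with the local correspondence and with
$L$-functions of pairs, and these Galois representations are pure of weight zero
\cite[Chapters~VI and~VII]{Laf02}.

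\item\label{A:RS} Let $\pi$ be unitary cuspidal, let $f\in\pi$, and let $\Phi$ be
the characteristic function of $\prod_v\cO_v^n$. For $\operatorname{Re}s>1$,
\[
 \int_{G(K)\backslash G(\A)}|f(\mathbf g)|^2\sum_{y\in K^n\setminus0}
 \Phi(y\mathbf g)\,|\det\mathbf g|^s\,d\mathbf g
 \ \in\ L(s,\pi\times\pi^\vee)\,\C[q^{s},q^{-s}].
\]
The integral unfolds to Whittaker integrals \cite[\S4]{JS81}. Each local integral
is a Laurent polynomial multiple of the local factor, and equals it at almost all
places \cite[Theorem~2.7]{JPSS83}.
\end{enumerate}

\section{Indecomposable bundles and generic residues}\label{sec:residues}

A parabolic bundle is absolutely indecomposable exactly when its endomorphism
algebra is $k$ modulo its radical. Since $k$ is perfect, an equivalent condition
is that $k$ is the only \'etale subalgebra.

\begin{lemma}\label{lem:theta}
Let $B=\End E_\bullet$. The character \eqref{eq:theta} is trivial on $k^\times$,
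and is nontrivial on $R^\times$ for every \'etale subalgebra $R\ne k$ of $B$. It
is trivial on $B^\times$ if and only if $E_\bullet$ is absolutely indecomposable.
The absolutely indecomposable parabolic bundles of a given degree form a bounded
family.
\end{lemma}

\begin{proof}
Triviality on $k^\times$ is the first condition of Definition~\ref{def:generic}.
Let $k'$ be a field factor of $R\ne k$, and let $e_{x,i}$ be the $k'$-dimension of
the corresponding summand of $\gr_{x,i}$. These numbers satisfy
\eqref{eq:subtype}. On $k'^\times$ the character $\theta$ is
$\prod\theta_{x,i}^{e_{x,i}}$ composed with the norm, so it is nontrivial. If
$E_\bullet$ is absolutely indecomposable, each automorphism is a scalar times a
unipotent one, and $\theta$ is trivial.

Finally, suppose that two consecutive Harder--Narasimhan slopes of $E$ differ by
more than $2g-2+|D|$. By Serre duality the corresponding extension of parabolic
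bundles splits. So the slopes of an indecomposable object of given degree are
bounded.
\end{proof}

In particular \eqref{eq:S} is a well-defined Laurent series.

Write the coordinates of $\lambda\in\Lambda(\bar k)$ as $\lambda_{x,i}$ and
$\lambda_1,\ldots,\lambda_n$. Call $\lambda$ \emph{generic} if the
$\lambda_{x,i}$ are distinct for each $x$, the $\lambda_j$ are distinct, and
\begin{equation}\label{eq:additive}
 \sum_{x,i}e_{x,i}\lambda_{x,i}+\sum_{j\in J}\lambda_j\ne0
\end{equation}
for all $(e_{x,i})$ as in \eqref{eq:subtype} and all $J$ with $|J|=r$. These
conditions remove finitely many proper hyperplanes from $\Lambda$. Say that
$\lambda$ has \emph{type $w$} if it is a rational point of the form of $\Lambda$
twisted by $w\in\WG$. Thus $\lambda_{x,i}\in k$, and Frobenius permutes the
$\lambda_j$ according to $w$.

We call $k$ \emph{large} if $q>n$, the point $x_0$ exists, and there is a generic
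$\lambda^w$ of each type $w$. Every extension of $k$ of sufficiently high degree
is large. For such an extension we compose $\theta$ with the norm, which
preserves genericity.

A \emph{$\lambda$-field} on $E_\bullet$ is a map
$\varphi:E\to E\otimes\omega_C(D+x_0)$ whose residues preserve the flags, act on
$\gr_{x,i}$ by $\lambda_{x,i}$, and have eigenvalues $\lambda_1,\ldots,\lambda_n$
at $x_0$. Let $\lambda$ be generic. By \eqref{eq:additive} and the residue
theorem, a $\lambda$-field has no proper invariant subbundle over $\bar k$. The
pair is therefore stable, and its automorphisms are scalars. Let
$a_\lambda(E_\bullet)$ be the number of $\Aut E_\bullet$-orbits of
$\lambda$-fields.

\begin{proposition}\label{prop:count}
If $k$ is large, then
\[
 \frac1{n!}\sum_{w\in\WG}\sgn(w)\,a_{\lambda^w}(E_\bullet)=
 \begin{cases}q^{N'}&\text{if $E_\bullet$ is absolutely indecomposable,}\\
 0&\text{otherwise.}\end{cases}
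\]
\end{proposition}

\begin{proof}
\emph{Idea.} The number of $\lambda$-fields is an additive character sum over
$B=\End E_\bullet$. Genericity lets us replace the additive characters by the
multiplicative character $\theta$.

\emph{The character sum.} Fix $\lambda=\lambda^w$, and put
$l(X)=\sum\lambda_{x,i}\tr(X\mid\gr_{x,i})$ for $X\in B$. Fix also a residue $Y'$
at $x_0$. The obstruction to finding a field with these residues lies in
$H^1(\mathcal E^+\otimes\omega_C(D))=B^*$. By the residue pairing it is the
functional $X\mapsto l(X)+\tr(Y'X_{x_0})$. When it vanishes, the fields form a
torsor under $H^0(\mathcal E^+\otimes\omega_C(D))$, which has dimension
$\dim B+N-1$. In either case their number is
\[
 q^{N-1}\sum_{X\in B}\psi\bigl(l(X)+\tr Y'X_{x_0}\bigr).
\]
Sum over the conjugates $Y'$ of a fixed $Y$, and apply \eqref{eq:fourier}. Write
$X=s+\nu$, and group the terms by the \'etale algebra $R=k[s]$, which embeds in
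$\End E_{x_0}$. Since $l(\nu)=0$, the number of $\lambda$-fields is
\begin{equation}\label{eq:fields}
 \sgn(w)\,q^{N'-1}\sum_{R,\nu}|Z_R|^{-1}\sum_{\gamma\in\Gamma_R}Q_\gamma(\nu)
 \sum_{s:\,k[s]=R}\psi\bigl(l(s)+\tr Y\gamma^{-1}s\gamma\bigr).
\end{equation}
Here $R$ runs over the \'etale subalgebras of $B$, and $\nu$ over the nilpotent
elements of $B$ commuting with $R$.

\emph{M\"obius inversion.} The functional
$s\mapsto l(s)+\tr Y\gamma^{-1}s\gamma$ vanishes on $k$. It is nonzero on each
subalgebra $R'\ne k$ of $R$, because its value on a nontrivial idempotent of
$R'\otimes\bar k$ is one of the sums \eqref{eq:additive}. Let $\mathfrak m(R)$ be
the M\"obius number of the interval $[k,R]$ in the poset of subalgebras. By
inversion, the innermost sum in \eqref{eq:fields} is $q\,\mathfrak m(R)$. Thus
\eqref{eq:fields} equals
$\sgn(w)q^{N'}\sum_{R,\nu}\mathfrak m(R)c_w(R,\nu)$. By \eqref{eq:average}, its
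signed average over $w$ is $q^{N'}\sum_{R,\nu}\mathfrak m(R)$.

On the other hand, write each element of $B^\times$ as $s(1+\nu)$, with $s$
semisimple and $\nu$ a commuting nilpotent. Lemma~\ref{lem:theta} and the same
inversion give
\[
 \sum_{\gamma\in B^\times}\theta(\gamma)=(q-1)\sum_{R,\nu}\mathfrak m(R).
\]
The left side is $|B^\times|$ if $E_\bullet$ is absolutely indecomposable, and is
zero otherwise. Every orbit of $\lambda$-fields has $|B^\times|/(q-1)$ elements,
so the proposition follows.
\end{proof}

\section{The section series and the perverse filtration}\label{sec:dolbeault}

For a generic $\lambda$ of type $w$, let $M_\lambda\subset\cN$ be the moduli
space of degree $d$ parabolic bundles with a $\lambda$-field. Over $\bar k$ it is
the fiber of $\widetilde\cN$ at $\lambda$, so it is smooth of dimension $2N'$. Put
\[
 S_\lambda(z)=\sum_{E_\bullet}a_\lambda(E_\bullet)\,|\PP H^0(E)|\,z^{\chi(E)},
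\]
where $E_\bullet$ runs over the parabolic bundles of all degrees.

\subsection{Spectral curves}

\begin{proposition}\label{prop:spectral}
For generic $\lambda$ we have
$z^{N'-1}(1-z)(1-qz)\,S_\lambda(z)=\mathsf T_{M_\lambda}(z)$.
\end{proposition}

\begin{proof}
Let $\mathcal A_\lambda\subset\mathcal A$ parametrize the spectral curves that
meet the fiber over $x_0$ in $\lambda_1,\ldots,\lambda_n$ and have multiplicity at
least $\mu_{x,i}$ at each point $(x,\lambda_{x,i})$. It is an affine subspace; if
it is empty, both sides vanish. Let $\varpi$ be a parameter at $x\in D$ and $y$ the
fiber coordinate. Over $\cO_x$ the equation of such a curve factors as
\[
 \prod_i\varpi^{\mu_{x,i}}f_i\bigl((y-\lambda_{x,i})/\varpi\bigr),
\]
with $f_i\in\cO_x[u]$ monic of degree $\mu_{x,i}$. Blow up the points
$(x,\lambda_{x,i})$. The strict transforms $\Sigma_a$ form a flat family over
$\mathcal A_\lambda$, given over $\cO_x$ by the disjoint curves $f_i(u)=0$. Each
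$\Sigma_a$ is locally planar and finite flat of degree $n$ over $C$. Its
multiplicities are therefore at most $n<p$.

A factor of the characteristic polynomial of degree $0<r<n$ would give a
logarithmic differential whose residues contradict \eqref{eq:additive}. Hence
$\Sigma_a$ is geometrically integral. Adjunction shows that twice its arithmetic
genus, minus two, is
\[
 n(2g-2)+n(n-1)(2g-1+|D|)-\sum_{x,i}\mu_{x,i}(\mu_{x,i}-1)=2N'-2 .
\]

The residue of a $\lambda$-field at $x$ is semisimple and determines the flag. So
over $\cO_x$ the field is a direct sum of operators $\lambda_{x,i}+\varpi u_i$,
and $f_i$ is the characteristic polynomial of $u_i$. This holds also in families.
The spectral correspondence \cite{BNR89} therefore identifies parabolic bundles
with a $\lambda$-field with torsion-free rank one sheaves $\mathcal F$ on the
curves $\Sigma_a$, by direct image to $C$. In particular
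$M_\lambda\to\mathcal A_\lambda$ is a relative compactified Jacobian. Its fibers
have dimension $N'$, so $\dim\mathcal A_\lambda=N'$.

The curve $\Sigma_a$ is Gorenstein. Dualizing a nonzero section
$\cO\to\mathcal F$ gives an ideal of colength $\chi(\mathcal F)+N'-1$. This is a
bijection from sheaves with a line of sections to finite subschemes, and
$\Aut\mathcal F=k^\times$. Consequently
\[
 S_\lambda(z)=z^{1-N'}\sum_{a\in\mathcal A_\lambda(k)}\sum_{r\ge0}
 |\Hilb^r(\Sigma_a)(k)|\,z^r .
\]
Now apply Proposition~\ref{prop:macdonald}.
\end{proof}

\subsection{Scaling the residues to zero}

\begin{proposition}\label{prop:deform}
If $k$ is large, then
$\displaystyle\frac1{n!}\sum_{w\in\WG}\sgn(w)\,\mathsf T_{M_{\lambda^w}}(z)
=(qz)^b\,\mathsf T_M(z)$.
\end{proposition}

\begin{proof}
\emph{Idea.} We apply the counting argument of \cite{CV04} to each perverse
cohomology sheaf separately, on the line joining $\lambda^w$ to the origin.

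Fix $w$ and put $\lambda=\lambda^w$. Twist the rational structures of $\Lambda$
and of the equivariant complex $\cK$ by $w$. The line through $\lambda$ is then
defined over $k$. Let $\cK'$ be the restriction of the twisted complex to
$\mathcal A\times\mathbf A^1$, and let $i_t$ be the inclusion of the slice at $t$.

For $t\in k^\times$, the complex $i_t^*\cK'$ is the Hitchin direct image of
$M_{t\lambda}$ with its natural Frobenius. Indeed, over this locus
$\widetilde\fr\to\fr$ is an \'etale $\WG$-cover. Scaling identifies $M_{t\lambda}$
with $M_\lambda$ over $k$. At $t=0$ we obtain $\cK|_{\mathcal A\times0}$, with
Frobenius composed with the Springer action of $w$.

Put $\cQ_m=\pH^m(\cK'[N'+1])$. Over $\bar k$, the complex $\cK'$ is the direct
image of the constant sheaf on $\widetilde\cN\times_\Lambda\mathbf A^1$, which is
smooth over $\mathbf A^1$. Lemma~\ref{lem:restrict} gives
\begin{equation}\label{eq:slices}
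 i_t^*\cQ_m[-1]=\pH^m(i_t^*\cK'[N']),\qquad
 i_0^!\cQ_m=i_0^*\cQ_m[-2](-1).
\end{equation}
These isomorphisms are natural, so they respect the twisted Frobenius.

Let $\tau(t)=\sum_{a\in\mathcal A(k)}\Tr(F_{(a,t)}\mid\cQ_m)$. Then
$\tau(t)=\tau(1)$ for $t\ne0$. The group $\Gm$ acts with positive weights on
$\mathcal A\times\mathbf A^1$ and on $\mathcal A$. The contraction principle on
both spaces, together with \eqref{eq:slices}, gives
\[
 \tau(0)+(q-1)\tau(1)=\Tr(F\mid o^!i_0^!\cQ_m)
 =q\Tr(F\mid o^!i_0^*\cQ_m)=q\,\tau(0),
\]
where $o$ is the origin of $\mathcal A$. Hence $\tau(1)=\tau(0)$, and
\[
 \mathsf T_{M_\lambda}(z)=\sum_m(-1)^{N'+m}z^m\sum_{a\in\mathcal A(k)}
 \Tr\bigl(wF_a\mid\pH^m(\cK|_{\mathcal A\times0}[N'])\bigr).
\]
The signed average over $w$ projects onto the sign component. By \eqref{eq:sign},
the $m$th perverse sheaf is then replaced by $\cP_{m-b}(-b)$, where $\cP_m$ refers
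to $M$. This is the asserted formula.
\end{proof}

\subsection{The first evaluation}

\begin{theorem}\label{thm:dolbeault}
We have $z^{N-1}(1-z)(1-qz)\,S(z)=q^{-N}\,\mathsf T_M(z)$.
\end{theorem}

\begin{proof}
Suppose first that $k$ is large. By Proposition~\ref{prop:count}, the signed
average of the series $S_{\lambda^w}$ is $q^{N'}S$.
Propositions~\ref{prop:spectral} and~\ref{prop:deform} give
\[
 q^{N'}z^{N'-1}(1-z)(1-qz)\,S(z)=(qz)^b\,\mathsf T_M(z),
\]
which is the theorem.

In general we therefore know the identity over $k_r=\F_{q^r}$ for all large $r$.
Solve it for $S$ and fix a power $z^\chi$. By the trace formula, the resulting
coefficient on the right side has the form $\sum c_i\alpha_i^r$, with nonzero
$\alpha_i$.

For the left side, use Lemma~\ref{lem:theta} to choose an open substack
$[X/\GL_e]$ of finite type containing all absolutely indecomposable parabolic
bundles with Euler characteristic $\chi$. By the same lemma, $|\GL_e(k_r)|$ times
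the coefficient of $z^\chi$ in $S$ is the sum of $\theta(\gamma)$ over the
$k_r$-rational triples consisting of a point of $X$, an automorphism $\gamma$ of
the corresponding parabolic bundle, and a line of sections. These triples form a
scheme of finite type, and $\theta(\gamma)$ is the trace function of a Kummer
sheaf on it. So after multiplication by $|\GL_e(k_r)|$ both sides have the form
$\sum c_i\alpha_i^r$. Two such expressions that agree for all large $r$ agree for
$r=1$.
\end{proof}

\begin{corollary}[Vanishing]\label{cor:vanishing}
Let $E_\bullet$ be absolutely indecomposable. Then $H^0(E)=0$ if $\chi(E)\le-N$,
and $H^1(E)=0$ if $\chi(E)\ge N$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:dolbeault} and Lemma~\ref{lem:M},
$S(z)\in z^{1-N}\C[[z]]$. All terms of \eqref{eq:S} are nonnegative, which gives
the first assertion. For the second, apply the first to
$E^\vee\otimes\omega_C$ with the dual flags. Its type is obtained by reversing
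each $\mu_x$, which changes neither $N$ nor the genericity of $\theta$.
\end{proof}

\section{The section series and adjoint $L$-functions}\label{sec:automorphic}

Let $\rho\in\cL$. The determinant of a proper nonzero local subsystem would be
tame of rank one, so the product of its local monodromies would be trivial. This
contradicts Definition~\ref{def:generic}, so $\rho$ is irreducible. The Euler
characteristic formula for the tame sheaf $\jmath_*\End\rho$ now gives
$\dim T_\rho=2N$, and
\begin{equation}\label{eq:L}
 L(s,\End\rho)=\frac{P_\rho(z)}{(1-z)(1-qz)},\qquad z=q^{-s}.
\end{equation}
Purity of $T_\rho$ follows from \ref{A:global} and \cite{Del80}.

\subsection{The spectral expansion}

Choose an id\`ele $\mathbf a$ of degree one. Let $\mathcal V$ be the space of
functions $f$ on $G(K)\backslash G(\A)/\mathbf a^\Z$ such that
$f(\mathbf gu)=\theta(u)f(\mathbf g)$ for $u\in U$. The absolute value $|f|$ is a
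function of the parabolic bundle. By Lemma~\ref{lem:theta}, it can be nonzero
exactly at the absolutely indecomposable ones. Thus $\mathcal V$ is
finite-dimensional.

\begin{lemma}\label{lem:expansion}
For each $\rho\in\cL$ there is a cusp form $f_\rho\in\mathcal V$, lying in a
unitary cuspidal representation attached to $\rho$, such that
\begin{equation}\label{eq:parseval}
 \sum_{\deg E=e}\frac{|f_\rho(E_\bullet)|^2}{|\Aut E_\bullet|}=1\quad(e\in\Z),
 \qquad
 \sum_{\rho\in\cL}\frac{|f_\rho(E_\bullet)|^2}{|\Aut E_\bullet|}=1 ,
\end{equation}
the second equality holding for each absolutely indecomposable $E_\bullet$.
\end{lemma}

\begin{proof}
\emph{Cuspidality.} This step is the argument of \cite{Del15}. Let
$f\in\mathcal V$, and let $f_P$ be its constant term along the standard parabolic
with Levi subgroup $L=\GL_r\times\GL_{n-r}$. By the Iwasawa and Bruhat
decompositions, $f_P$ is determined by its values at the elements
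$\mathbf m\sigma$, where $\mathbf m\in L(\A)$ and $\sigma$ is a tuple of
permutation matrices at the places in $D$. For $t\in k^\times$ put
$\mathbf t=\diag(t1_r,1_{n-r})$. Then
\[
 f_P(\mathbf m\sigma)=f_P(\mathbf t\mathbf m\sigma)
 =\theta(\sigma^{-1}\mathbf t\sigma)f_P(\mathbf m\sigma).
\]
As a character of $t$, the factor on the right is one of the nontrivial products
in Definition~\ref{def:generic}. Hence $f_P=0$.

\emph{A basis.} By multiplicity one and \ref{A:local}, $\mathcal V$ is an
orthogonal sum of lines. There is one line for each cuspidal $\pi$ with central
character trivial on $\mathbf a$, unramified outside $D$, and of the prescribed
type at $D$.

An irreducible $\rho\in\cL$ has a Weil structure, unique up to a scalar. Exactly
$n$ of these structures have determinant trivial on $\mathbf a$. They are pairwise
nonisomorphic, and they extend to Galois representations \cite[\S1.3]{Del80}. By
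\ref{A:global} they correspond to the twists $\pi\otimes\zeta^{\deg}$, with
$\zeta^n=1$, of one $\pi$ as above, and every $\pi$ arises in this way. So
$\mathcal V$ has an orthogonal basis $f_\rho\zeta^{\deg}$, indexed by $\rho\in\cL$
and $\zeta^n=1$.

Let $f_{\rho,e}$ be the restriction of $f_\rho$ to the degrees congruent to $e$
modulo $n$. Orthogonality of the twists gives
$\sum_{e\bmod n}\zeta^e\|f_{\rho,e}\|^2=0$ for $\zeta\ne1$. Hence the norm
$\|f_{\rho,e}\|$ does not depend on $e$, and we scale it to be one. This is the
first equality. Each $f_{\rho,e}$ is a combination of the twists of $f_\rho$.
Therefore, for fixed $e$, the $f_{\rho,e}$ form an orthonormal basis of the degree
$e$ part of $\mathcal V$. The second equality is Parseval's identity for the
function supported at $E_\bullet$.
\end{proof}

\subsection{The second evaluation}

\begin{theorem}\label{thm:automorphic}
We have
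$\displaystyle z^{N-1}(1-z)(1-qz)\,S(z)=\sum_{\rho\in\cL}P_\rho(z)/P_\rho(1)$.
\end{theorem}

\begin{proof}
\emph{Idea.} The contribution of $\rho$ is divisible by $P_\rho$. By the vanishing
theorem it has degree at most $2N$, which is the degree of $P_\rho$. No ramified
local integral has to be computed.

Put
\[
 R_\rho(z)=\sum_\chi r_\rho(\chi)z^\chi,\qquad
 r_\rho(\chi)=\sum_{\chi(E)=\chi}\frac{|f_\rho(E_\bullet)|^2}{|\Aut E_\bullet|}\,
 |\PP H^0(E)| .
\]
The second equality in \eqref{eq:parseval} gives $S=\sum_\rho R_\rho$. The first,
together with Corollary~\ref{cor:vanishing}, gives
\[
 r_\rho(\chi)=0\quad(\chi\le-N),\qquad
 r_\rho(\chi)=\frac{q^\chi-1}{q-1}\quad(\chi\ge N).
\]
It follows that
\[
 H_\rho(z)=z^{N-1}(1-z)(1-qz)R_\rho(z)
\]
is a polynomial of degree at most $2N$. The polar part of the rational function
$R_\rho$ at $z=1$ is $-1/((q-1)(1-z))$, so $H_\rho(1)=1$.

For the bundle attached to $\mathbf g$ we have
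$\sum_{y\ne0}\Phi(y\mathbf g)=q^{h^0(E)}-1$ and
$|\det\mathbf g|^s=z^{\deg E}$. Thus $R_\rho$ is the integral in \ref{A:RS} for
$f_\rho$, up to a nonzero constant and a power of $z$. By \ref{A:global} and
\eqref{eq:L}, the polynomial $P_\rho$ divides $H_\rho$ in $\C[z,z^{-1}]$. Since
$P_\rho(0)=1$, it divides $H_\rho$ in $\C[z]$. As $\deg P_\rho=2N$, the quotient
is a constant. Evaluating at $z=1$ gives $H_\rho=P_\rho/P_\rho(1)$. Summing over
$\rho$ proves the theorem.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorems~\ref{thm:dolbeault} and~\ref{thm:automorphic}, the left side of
\eqref{eq:main} is $q^{-N}\mathsf T_M(z)$. By Lemma~\ref{lem:duality}, so is the
right side.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:table}]
Over $\F_{q^r}$, the characters composed with the norm are generic and define the
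same representations of inertia. Let $B_{m,j}$ consist of the numbers
$q^m/\alpha$, where $\alpha$ runs over the eigenvalues of $F$ on
$\Gr^P_mH^j(M)$. Theorem~\ref{thm:main} over $\F_{q^r}$ gives the formula, and
Lemma~\ref{lem:M} gives the absolute values. For fixed $m$, different values of
$j$ give different absolute values, so no terms cancel. Uniqueness follows from
the linear independence of the sequences $(\beta^r)_{r\ge1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:betti}]
Take the degree and the rational parabolic weights matched with the eigenvalues
of $\MB$ by nonabelian Hodge theory. Genericity of the eigenvalues means that no
proper numerical type has the same slope. Let $M_\C$ be the resulting Higgs moduli
space. The $P=W$ theorem gives
\[
 \dim\Gr^P_mH^j(M_\C)=\dim\Gr^W_{2m}H^j(\MB).
\]
In this generality it is \cite[Corollary~4]{Su26}; for closed curves and for full
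flags see \cite{MS24,HMMS}. The Hitchin map is defined over the number field. By
generic base change \cite[\S6.1]{BBD82}, its perverse filtration specializes
isomorphically at all but finitely many primes. Corollary~\ref{cor:table} now
gives (i).

The variety $\MB$ is smooth, so $\Gr^W_0H^j(\MB)=0$ for $j>0$. It is connected
\cite{HLRV13}. Hence $\Gr^P_0H^*(M)$ is the line $H^0(M)$, on which $F$ acts
trivially. Putting $z=0$ in \eqref{eq:main} gives (ii).

Suppose that $g=0$. By Mellit's formula \cite{Mel20}, $|M(\F_{q^r})|$ is a
polynomial in $q^r$. Together with purity and Poincar\'e duality, this shows that
the odd cohomology of $M$ vanishes and that every eigenvalue of $F$ on $H^j(M)$
is $q^{j/2}$. The right side of \eqref{eq:main} is therefore
\[
 \sum_{m,j}\dim\Gr^W_{2m}H^j(\MB)\,(qz)^mq^{-j/2}=\WH(\MB;qz,q^{-1/2}),
\]
which proves (iii).
\end{proof}

\end{document}
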